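\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\cc}{\mathfrak c}
\newcommand{\g}{\mathsf g}
\newcommand{\h}{\mathsf h}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ReT}{Re}
\DeclareMathOperator{\ImT}{Im}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[]{Invariant measures and energy cascade for the periodic cubic Schr\"odinger equation with white noise dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

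\begin{document}

\begin{abstract}
We classify the invariant probability measures on $L^2$ of the cubic Schr\"odinger equation with white noise dispersion on the circle: all of them are concentrated on plane waves. The noise is a single Brownian motion of arbitrarily small intensity. It follows that, for every initial value and in time average, almost surely at most one Fourier mode survives. The energy tends to infinity along times of density one unless the ratio of momentum to mass is an integer. With Dirichlet boundary conditions, the whole mass of every $L^2$ solution escapes to infinite frequency in time average.
\end{abstract}

\maketitle
{\small\noindent{\bf AMS Classification.} 60H15. 35Q55. 37L40. 37L55. 37H15. 65C30.

\bigskip\noindent{\bf Keywords.} Stochastic Schr\"odinger equations. White noise dispersion. Invariant measures. Growth of Sobolev norms. Furstenberg entropy. Long-time approximation.}

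\section{Introduction}

This article is about the long-time behaviour of the equation
\begin{equation}\label{prob}
\ii\,\dd u+\alpha\Delta u\,\dd t+\varepsilon\Delta u\circ\dd\beta\pm|u|^2u\,\dd t=0,\qquad x\in\T=\R/2\pi\Z .
\end{equation}
Here $\beta$ is a real standard Brownian motion, $\alpha\in\R$, $\varepsilon\ne0$, and the product is that of Stratonovich. The equation models an optical fibre with random dispersion, and the case $\alpha=0$ is usually called white noise dispersion \cite{Marty,dBD}.

Much is known on bounded time intervals. Well-posedness on the line was proved in \cite{dBD,DT}, and global well-posedness in $L^2(\T)$ in \cite{CG,Stewart}. Time integrators were analysed in \cite{Marty,BdBD,CD}. Br\'ehier and Cohen \cite{BC} proved strong order one for a splitting scheme when the cubic nonlinearity is nonlocal. Their proof rests on the conservation of the $L^2$-norm and on Sobolev bounds which grow with the time horizon. The noise destroys the conservation of energy, but these works do not decide whether the Sobolev norms actually grow, or whether the solution can settle into a statistical equilibrium. For large times, we only know of decay results for small data and high powers on the line \cite{DGM}.

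When $\varepsilon=0$ and $\alpha\neq0$, equation \eqref{prob} is integrable. In the defocusing case all $L^2$ solutions are almost periodic \cite{GK}, so that the closure of each orbit carries an invariant measure. Growth of Sobolev norms is known for Schr\"odinger equations with a random potential, see \cite{EKS,Ner} for linear equations and \cite{DN} for unboundedness in the nonlinear case. A random potential moves mass between Fourier modes by itself. The noise in \eqref{prob} does not: it preserves the modulus of every Fourier coefficient, so any transfer has to come from the nonlinearity.

Our main result, Theorem~\ref{th-main}, states that every invariant probability measure of \eqref{prob} on $L^2(\T)$ is concentrated on plane waves. No moment or regularity assumption is made. This yields almost sure cascade results for individual initial values, with no smallness or randomization of the data (Corollaries~\ref{cor-one}--\ref{cor-dir}). To our knowledge, neither the classification nor the growth of Sobolev norms for \eqref{prob} has been established in the literature.

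We prove that an invariant measure has zero Furstenberg entropy \cite{Fur}, and is therefore preserved by almost every realization of the flow. In finite dimension, this entropy is governed by the contraction of volume \cite{Led,Bax,BBP}, and the principle underlies rigidity theorems such as \cite{BRH}. The space $L^2$ has no volume. We replace it by the information that a noisy observation carries about the solution, and we compare two times by a Gaussian interpolation in the style of \cite{GT}. Two facts about \eqref{prob} make this work: the linearized flow is orthogonal up to a trace class operator, and a bracket condition holds at every point other than a plane wave, modulo symmetries. The notion of tangent direction to a measure that we use goes back to \cite{Wea,AM}.

Section~\ref{sec-not} collects notation and tools, and Section~\ref{sec-ex} gives estimates on the exact solution. The main results are stated in Section~\ref{sec-main}. The bracket condition is established in Section~\ref{sec-orb}, and the main theorem is proved in Section~\ref{sec-ent}. The letter $C$ stands for constants whose value may change.

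\section{Setting and useful results}\label{sec-not}

We write $u=\sum u_k\e^{\ii kx}$ and identify $L^2(\T)$ with the real Hilbert space $H=\ell^2(\Z,\mathbb C)$, with inner product $(u,v)=\ReT\sum u_k\bar v_k$. The projection on the modes $|k|\le N$ is $\Pi_N$, and $\B$ is the closed ball of a fixed radius $R$. A \emph{plane wave} is a function $c\,\e^{\ii kx}$ with $c\in\mathbb C$. A \emph{symmetry} is a map
\[
(u_k)\mapsto(c\zeta^ku_k)\qquad\text{or}\qquad (u_k)\mapsto(c\zeta^ku_{\kappa-k}),\qquad |c|=|\zeta|=1,\ \kappa\in\Z .
\]
The second kind is a \emph{reflection of index} $\kappa$. We denote by $V(u)$ the closed complex subspace fixed by all the symmetries which fix $u$.

By conjugation and scaling, we may take the sign $+$ and $\varepsilon=1$ in \eqref{prob}. Set $w(t)=\alpha t+\beta(t)$. For an integer $\kappa$, to be chosen later, let $(S(s)u)_k=\e^{-\ii sk(k-\kappa)}u_k$. This is $\e^{\ii s\Delta}$ followed by a translation. Define
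\[
Y^n(v)_k=\ii\sum_{ab=n}v_{k+a}v_{k+b}\bar v_{k+a+b}\quad(n\ne0),\qquad Y^0(v)_k=-\ii|v_k|^2v_k .
\]
With $\N(v)=\ii(|v|^2-2\norm v^2)v$, one has $\N_s(v):=S(-s)\N(S(s)v)=\sum_n\e^{2\ii ns}Y^n(v)$. In the interaction picture, the equation becomes
\begin{equation}\label{young}
v(t)=u+\sum_{n\in\Z}\int_0^tY^n(v)\,\dd\ell_n,\qquad \ell_n(t)=\int_0^t\e^{2\ii nw(r)}\,\dd r .
\end{equation}
We write $\Psi_tu=v(t)$ and $\Phi_t=S(w(t))\Psi_t$. Up to a translation and the phase $\e^{2\ii t\norm u^2}$, $\Phi_tu$ is the solution of \eqref{prob} starting from $u$.

Let $[\,\cdot\,]_\gamma$ be the H\"older seminorm in time. A \emph{control} on $[0,T]$ is a family $\ell=(\ell_n)$ with $\ell_n(0)=0$, $\ell_{-n}=\bar\ell_n$ and $|\ell|_*=\sup_n\langle n\rangle^{2/3}[\ell_n]_{0.61}<\infty$. The numerical exponents are only convenient choices. The first estimate below is of the type proved in \cite{CatG}.

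\begin{lemma}\label{lem-bm}
Let $w=\beta+f$, with $f$ deterministic and continuous. On $[0,T]$ there is a random variable $\Xi\ge1$, whose moments are all bounded independently of $f$, such that
\begin{equation}\label{bm}
[\ell_n]_{0.62}\le\Xi\langle n\rangle^{-0.7},\qquad
\sup_x\Big[\sum_{a\in\mathcal I}\e^{\ii ax}\ell_{ab}\Big]_{0.42}\le\Xi A^{-0.04}|b|^{-1},
\end{equation}
for all $n$, all dyadic $A\geq1$, all $1\le|b|<2A$ and all intervals $\mathcal I\subset\pm[A,2A)$.
\end{lemma}

\begin{proof}
Let $\tau=t-s$ and $n\neq0$. By the Clark--Ocone formula, $\ell_n(t)-\ell_n(s)$ is the sum of a term bounded by $\min(\tau,n^{-2})$ and of $\int_s^tc_n(r)\e^{2\ii n\beta(r)}\dd\beta(r)$, where
\[
c_n(r)=2\ii n\int_r^t\e^{2\ii nf(q)-2n^2(q-r)}\dd q,\qquad |c_n|\le|n|^{-1}.
\]
Its $L^p(\Omega)$-norm is thus at most $C\min(\tau,\sqrt\tau/|n|)\le C\tau^{5/8}|n|^{-3/4}$. Kolmogorov's criterion with $p$ large gives the first bound.

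For the increment of the sum, the triangle inequality gives the bound $C\sqrt\tau/|b|$. Its martingale integrand $Z(r)=\sum_ac_{ab}(r)\e^{\ii a(x+2b\beta(r))}$ satisfies, for every $r_0$,
\[
\E\Big[\int_{r_0}^t|Z|^2\dd r\,\Big|\,\mathcal F_{r_0}\Big]\le\frac1{A^2b^2}\sum_{a,a'\in\mathcal I}\int_0^T\e^{-2b^2(a-a')^2r}\dd r\le\frac C{Ab^2}.
\]
Khasminskii's lemma and the Burkholder inequality then give the bound $CA^{-1/2}/|b|$. Interpolation yields $C\tau^{0.45}A^{-0.05}/|b|$. The supremum in $x$ costs $A^{1/p}$ by Bernstein's inequality, and there are at most $CA^3$ pairs $(b,\mathcal I)$. We conclude by Kolmogorov's criterion.
\end{proof}

Let $c=(c_n)$ be finitely supported with $c_{-n}=\bar c_n$, and put $Y_c=\sum c_nY^n$. We call $c$ \emph{admissible} if $c_0=1$ and $\psi_c(s)=\sum c_n\e^{-2\ii ns}>0$.

\begin{lemma}\label{lem-supp}
A closed set of controls which contains the control of almost every path $w$ contains $\ell_n(t)=\int_0^tc_n(r)\dd r$ for every piecewise constant admissible $c(\cdot)$.
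\end{lemma}

\begin{proof}
Let $f_\eta'=1/(\eta\,\psi_{c(t)}(f_\eta))$ and $f_\eta(0)=0$. By the Cameron--Martin theorem, the control of $\beta+f_\eta$ is almost surely in the set. The function $f_\eta$ winds quickly, with occupation density $\psi_c$. Hence, as $\eta\to0$, the $n$-th component of this control converges uniformly to $\int_0^tc_n\e^{2\ii n\beta}\dd r$. The first bound in \eqref{bm} is uniform in $\eta$, so the convergence holds in probability for $|\cdot|_*$. The limit is therefore almost surely in the set. Finally, only finitely many $c_n$ are nonzero, and $\sup|\beta|$ is arbitrarily small with positive probability.
\end{proof}

We shall use two known theorems. We denote by $\mathsf I(\cdot\,;\cdot)$ the mutual information. A \emph{white noise} is a complex sequence whose real and imaginary parts are independent standard Gaussians.

\smallskip\noindent\emph{The Gaussian channel} \cite{GSV}. Let $(U^0,U^1)$ be a bounded random variable in $H\times H$, and let $\xi=(\xi^0,\xi^1)$ be an independent pair of independent white noises. Put $y=(\sqrt{1-\theta}\,U^0,\sqrt\theta\,U^1)+\delta\xi$. Then $\varphi(\theta)=\mathsf I(U;y)$ is finite and continuous on $[0,1]$. If $U'$ is a copy of $U$, conditionally independent and with the same conditional law given $y$, then
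\begin{equation}\label{immse}
\varphi'(\theta)=\frac1{4\delta^2}\E\big[\norm{U^1-U'^1}^2-\norm{U^0-U'^0}^2\big].
\end{equation}
This is the identity between the derivative of the information and half the minimal mean-square error, applied to each component.

\smallskip\noindent\emph{The multiplicative ergodic theorem} \cite{LL}, see also \cite{GTQ}. Let $(J_T)_{T\in\Z}$ be a measurable cocycle of invertible operators on a separable Hilbert space, over an invertible probability preserving base. Assume that $\log^+\norm{J_1^{\pm1}}$ is integrable and that each $J_T$ is the sum of an orthogonal and a compact operator. Then, for every $\eta>0$, the space almost surely splits as $E^+\oplus E^0$, where $J_{-T}e\to0$ for $e\in E^+$ and $\limsup_{T\to\infty}T^{-1}\log\norm{J_Te}\le\eta$ for $e\in E^0$.

\section{Properties of the exact solution}\label{sec-ex}

On a given time interval, let $\norm f_\gamma=\sup|f|+[f]_{0.6}$. For $j\in\Z$, set
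\[
\norm v_\X^2=\sum_k\norm{v_k}_\gamma^2,\qquad \norm h_{\X_j}=\sup_k\frac{\norm{h_k}_\gamma}{\langle k-j\rangle^{0.01}},\qquad |z|_j=\sup_k\frac{|z_k|}{\langle k-j\rangle^{0.01}} .
\]
Let $W$ be the completion of $H$ for $|\cdot|_0$. A white noise $\xi$ belongs to $W$, and the moments of $|\xi|_j$ are finite and independent of $j$. An interval is called \emph{short} if its length is at most $c(1+R^2|\ell|_*)^{-100}$, where $c$ is a small absolute constant. The next proposition is a variant of the theory of \cite{CG}.

\begin{proposition}\label{prop-ex}
For every control, \eqref{young} has a unique solution in $\X$, and the following hold.
\begin{enumerate}
\item $\Psi_t$ is a smooth symplectic diffeomorphism of $H$. It preserves the norm and commutes with the symmetries. The solution and its linearization depend continuously, in $\X$, on $(\ell,u)$.
\item On a short interval, solutions in $\B$ satisfy $\norm v_\X\le2R$. The difference $h$ of two such solutions $v,v'$ solves a linear equation with coefficients $v,v'$, which is the linearized equation when $v'=v$. This equation is well posed in $H$ and in $W$, continuously with respect to its coefficients, and $\norm h_{\X_j}\le2|h(t_0)|_j$ for all $j$ and all $t_0$ in the interval.
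\item $\Psi_t$ is weakly continuous on $\B$.
\item For the control of a path $w$ and every $v\in\X$, $\int\norm{S(w(t))v(t)}_{L^4}^4\dd t\le C(w)\norm v_\X^4$.
\end{enumerate}
\end{proposition}

\begin{proof}
On an interval of length $\tau\le1$, Young's inequality gives
\[
\Big\lVert\int_{t_0}^\cdot f\,\dd\ell_n\Big\rVert_\gamma\le C\tau^{0.01}\langle n\rangle^{-2/3}|\ell|_*\norm f_\gamma .
\]
For $\rho>1/2$, the Cauchy--Schwarz inequality in $(a,b)$ shows that $\sum_{ab\ne0}|ab|^{-\rho}f_{k+a}g_{k+b}h_{k+a+b}$ is bounded from $(\ell^2)^3$ to $\ell^2$. It is also bounded into $\ell^\infty$ when any one factor is in $\ell^\infty$ and the other two are in $\ell^2$. The weight in $\X_j$ only changes $\rho=2/3$ into $2/3-0.01$. A contraction argument gives local well-posedness, smooth dependence and (2). The same bounds give (4) after expanding the $L^4$-norm.

Each $Y_c$ is a Hamiltonian vector field which preserves the norm and commutes with the symmetries. These properties pass to \eqref{young} by truncating and mollifying $\ell$, since the estimates persist with slightly smaller exponents. This gives global existence and (1).

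For (3), the terms with $|ab|>L$ contribute $O(L^{-0.1})$, and finitely many terms remain for each $k$. So if the data converge weakly, any modewise limit of the solutions, obtained from Ascoli's theorem, solves \eqref{young}. We conclude by uniqueness.
\end{proof}

The equation also preserves $H^s$ \cite{CG}. For $s>1/2$, the same approximation shows that the momentum $\mathcal P(u)=\sum k|u_k|^2$ is conserved. The next lemma is the estimate that allows us to work in $L^2$.

\begin{lemma}\label{lem-block}
Let $v,v'$ be solutions for the Brownian control on an interval $[t_0,t_1]$ of length at most one, and let $h$ solve the linear equation of Proposition~\ref{prop-ex}, with either $h=v-v'$ or $v'=v$. Then
\[
\norm{h(t_1)}^2-\norm{h(t_0)}^2=\sum_{A\ \mathrm{dyadic}}\ \sum_{j\in A\Z}Q_{A,j},\qquad
|Q_{A,j}|\le C\Xi A^{-0.01}\norm v_{A,j}\norm{v'}_{A,j}\norm h_{\X_j}^2 .
\]
Here $Q_{A,j}$ is a multilinear expression in $(v,v',h,h)$, and $\norm v_{A,j}$ is the $\X$-norm of the modes $|k-j|\le5A$. Moreover, if $J=D\Psi_T(u)$, then $J^TJ-1$ is of trace class, uniformly for $u\in\B$.
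\end{lemma}

\begin{proof}
Two solutions of $\dot u=\ii|u|^2u$ satisfy $\frac\dd{\dd t}\norm{u-u'}^2=2\ImT\int\bar u\bar u'(u-u')^2$, for the normalized measure. The same algebra shows that the left-hand side in the lemma equals
\[
2\ImT\Big(\sum_{k}\sum_{ab\ne0}\int h_{k+a}h_{k+b}\bar v_k\bar v'_{k+a+b}\,\dd\ell_{ab}-\sum_k\int h_k^2\bar v_k\bar v_k'\,\dd t\Big).
\]
Let $Q_{A,j}$ collect the terms with $j\le k<j+A$ and $A\le\max(|a|,|b|)<2A$, the last sum being put in $A=1$. By symmetry, assume $|a|\ge|b|$, and fix $b$. The sum then pairs the sequence $(h_{k+b}\bar v_k)_k$ with a convolution of $(h_k\bar v'_{k+b})_k$. By \eqref{bm}, this convolution operator on $\ell^2$ is $0.42$-H\"older in time, with constant $C\Xi A^{-0.04}/|b|$. Since $0.6+0.42>1$, Young's inequality applies. On the block, $\norm{h_k}_\gamma\le CA^{0.01}\norm h_{\X_j}$, and the sum over $b$ costs $\log(2A)$. This proves the bound.

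Taking $v'=v$, we get $|(z,(J^TJ-1)z)|\le C\norm z_{\ell^\infty}^2$ for $z\in H$. By polarization, $J^TJ-1$ maps $\ell^\infty$ to $\ell^1$. Apply it to a vector of random signs. Khintchine's inequality shows that the $\ell^2$-norms of its rows are summable, so it is of trace class.
\end{proof}

\section{Long-time behaviour}\label{sec-main}

A Borel probability measure $\mu$ on $H$ is \emph{invariant} if a solution whose initial value has law $\mu$, and is independent of $\beta$, has law $\mu$ at all times. The main result is the following.

\begin{theorem}\label{th-main}
Let $\alpha\in\R$ and $\varepsilon\ne0$, with either sign in \eqref{prob}. Every invariant probability measure of \eqref{prob} on $L^2(\T)$ is concentrated on the set of plane waves.
\end{theorem}

The proof occupies Sections~\ref{sec-orb} and~\ref{sec-ent}. Each circle $\{c\,\e^{\ii kx}:|c|=r\}$ does carry an invariant measure, so the statement is optimal. We first derive its consequences for individual solutions.

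\begin{corollary}\label{cor-one}
For every $u(0)\in L^2(\T)$, almost surely, for all $k\ne l$,
\[
\lim_{T\to\infty}\frac1T\int_0^T|u_k(t)|\,|u_l(t)|\,\dd t=0 .
\]
\end{corollary}

\begin{proof}
Take $\kappa=0$. By Proposition~\ref{prop-ex}, $\Phi_tu(0)$ is a Feller process on a ball with the weak topology, which is compact and metrizable. By Breiman's law of large numbers \cite{Bre}, almost surely all limit points of $T^{-1}\int_0^T\delta_{\Phi_tu(0)}\dd t$ are invariant for $\Phi$. After averaging over phases they are invariant for \eqref{prob}, so they are concentrated on plane waves. The function $|u_k||u_l|$ is weakly continuous and vanishes on plane waves.
\end{proof}

\begin{corollary}\label{cor-sob}
Let $s>1/2$ and $u(0)\in H^s(\T)\setminus\{0\}$, with $\mathcal P(u(0))/\norm{u(0)}^2\notin\Z$. Almost surely, for every $K<\infty$,
\begin{equation}\label{dens}
\lim_{T\to\infty}\frac1T\,\big|\{t\le T:\norm{u(t)}_{H^s}\le K\}\big|=0 .
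\end{equation}
\end{corollary}

\begin{proof}
The functions with $H^s$-norm at most $K$, and with the mass and momentum of $u(0)$, form a compact set which contains no plane wave. All the limit points considered above give it measure zero.
\end{proof}

\begin{corollary}\label{cor-dir}
Consider \eqref{prob} on $(0,\pi)$ with Dirichlet boundary conditions. For every $u(0)\in L^2(0,\pi)$, almost surely,
\[
\lim_{T\to\infty}\frac1T\int_0^T\norm{\Pi_Nu(t)}^2\dd t=0\qquad\text{for all }N .
\]
If $u(0)\ne0$, then \eqref{dens} holds for every $s>0$. Moreover, any approximation $\tilde u(t)$ which lies in a fixed finite-dimensional space and conserves the $L^2$-norm of $u(0)$ satisfies $T^{-1}\int_0^T\norm{u-\tilde u}^2\dd t\to2\norm{u(0)}^2$.
\end{corollary}

\begin{proof}
Extend $u$ to an odd function, so that $u_0=0$ and $|u_k|=|u_{-k}|$, and apply Corollary~\ref{cor-one} with $l=-k$. The other claims follow from the conservation of the norm.
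\end{proof}

The last statement applies to spatial discretizations of the splitting scheme of \cite{BC} that conserve the norm. For any fixed number of modes, the numerical and exact solutions eventually become orthogonal in time average.

\begin{remark}
Our argument gives no rate of growth. On the circle, when $\mathcal P/\norm u^2$ is an integer, it does not exclude that a solution spends most of its time near a plane wave.
\end{remark}

\section{Orbits of the averaged flows}\label{sec-orb}

Let $\phi_c$ be the time-one flow of $Y_c$, and let $\mathcal G$ be the set of words $\g=\phi_{c^1}\circ\dots\circ\phi_{c^m}$. The vector field $Y^n$ equals $\frac\ii2\partial_{\bar v}P_n$, where
\[
P_n(v)=\sum_k\sum_{ab=n}v_{k+a}v_{k+b}\bar v_k\bar v_{k+a+b}\quad(n\ne0),\qquad P_0(v)=-\sum_k|v_k|^4 .
\]
We use the notation
\[
I_k=|v_k|^2,\qquad m_k=v_{k-1}v_{k+1}\bar v_k^2,\qquad d_k=e_{k-1}-2e_k+e_{k+1},\qquad\omega_k=d_k\cdot I ,
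\]
where $(e_k)$ is the canonical basis. Thus $P_{-1}=2\sum m_k$. For a fixed $u$, these quantities are evaluated at $v=\g u$, and $\equiv$ means equality for all $\g\in\mathcal G$. They are real analytic in the parameters $c^1,\dots,c^m$, and any two words belong to a common analytic family. Such functions therefore form an integral domain. We use this fact freely.

\begin{proposition}\label{prop-orb}
Assume that $u\in H$ is not a plane wave.
\begin{enumerate}
\item Let $h\in V(u)$ satisfy $\dd P_n(\g u)\,D\g(u)h=0$ for all $n$ and $\g$. Then $h_k=\ii(a+bk)u_k$ for some $a,b\in\R$.
\item There are $k_0\in\Z$ and $r\ge1$ such that all the $\g u$ have their spectrum in $k_0+r\Z$ and, after relabelling $k_0+rk$ as $k$, one has $I_k\not\equiv0$ and $\omega_k\not\equiv\omega_l$ for distinct $k,l\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The flow of $Y^0$ multiplies $v_k$ by $\e^{-\ii tI_k}$, and hence $m_k$ by $\e^{-\ii t\omega_k}$. Along the flow of $cY^{-1}+\bar cY^1$, one has
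\begin{equation}\label{Idot}
\dot I_k=2\ImT(c\,d_k\cdot m).
\end{equation}

\noindent$\bullet$ \emph{The spectrum.} Let $\mathcal S=\{k:v_k\not\equiv0\}$, and let $r$ be the smallest gap in $\mathcal S$. If $j\notin\mathcal S$, then $Y^{r^2}(v)_j\equiv0$. A nonzero term of this sum requires $|a|,|b|\ge r$, so that
\begin{equation}\label{hole}
v_{j+r}^2\bar v_{j+2r}\equiv-v_{j-r}^2\bar v_{j-2r}.
\end{equation}
Start from two points of $\mathcal S$ at distance $r$. By \eqref{hole}, $\mathcal S$ contains their whole arithmetic progression, except for \emph{holes} with two points of $\mathcal S$ on each side. By minimality of $r$, it contains nothing else. We relabel so that $r=1$, which turns $Y^{nr^2}$ into $Y^n$. Note that elements of $V(u)$ are supported in the progression.

At a hole $j$, take moduli and $Y^0$-frequencies in \eqref{hole}. Both $I_{j\pm1}^2I_{j\pm2}$ and $\lambda=2I_{j\pm1}-I_{j\pm2}$ are independent of the sign. Since $x^2(2x-\lambda)$ is increasing for $x>\max(0,\lambda/2)$,
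\begin{equation}\label{hole2}
I_{j+1}\equiv I_{j-1},\qquad I_{j+2}\equiv I_{j-2}.
\end{equation}

\noindent$\bullet$ \emph{Propagation of a reflection.} Suppose that $I_k\equiv I_{\kappa-k}$ and $m_k\equiv m_{\kappa-k}$ for $|k-\kappa/2|\le1$. We claim that this holds for all $k$. Assume it up to $k>\kappa/2$. By \eqref{Idot}, $d_k\cdot m\equiv d_{\kappa-k}\cdot m$, which gives the identity for $m_{k+1}$. If $k-1,k\in\mathcal S$, the identity $|m_k|\equiv|m_{\kappa-k}|$ gives the one for $I_{k+1}$. Otherwise $k-1$ or $k$ is a hole, so is its mirror image, and we use \eqref{hole2}. This proves the claim.

By \eqref{hole2}, the hypothesis holds around any hole. A nonzero summable sequence has at most one centre of symmetry, so there is at most one hole.

Call $k$ \emph{active} if $k,k\pm1\in\mathcal S$. In the symmetric situation above, the unimodular ratios $\sigma_k=v_{\kappa-k}/v_k$ satisfy $\sigma_{k-1}\sigma_{k+1}=\sigma_k^2$ for active $k$. If there is no hole, then $\sigma_k=c\zeta^k$. If there is a hole, which we put at $0$, then \eqref{hole} gives $\sigma_k=-\zeta^k$. So some $\g u$ is fixed by a reflection of index $\kappa$, and therefore so is $u$.

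\noindent$\bullet$ \emph{Classes and colours.} Say that two active indices are in the same \emph{class} if $\omega_j\equiv\omega_k$. Say that two indices of $\mathcal S$ have the same \emph{colour} if $I_k\equiv\theta I_j$ for a constant $\theta$. For a class $\cc$, put $z_\cc=\sum_{l\in\cc}m_ld_l$. Let $Q(I)$ be a polynomial in finitely many variables which is constant on the orbit. Differentiating with \eqref{Idot} and separating the $Y^0$-frequencies gives
\begin{equation}\label{star}
\nabla Q(I)\cdot z_\cc\equiv0\qquad\text{for every class }\cc .
\end{equation}
If $\omega$ were constant on a class $\cc$, then \eqref{star} would give $d_j\cdot z_\cc\equiv0$ for $j\in\cc$. Then $z_\cc\equiv0$, and so $m_l\equiv0$ on $\cc$, which is false. Since $\omega_l\to0$, all classes are finite.

Let $\mathcal E$ be the space of real $\lambda\in\ell^2(\mathcal S)$ such that $d_k\cdot\lambda$ is constant on each class. It contains every value of $I$. By \eqref{star} with $Q=\omega_j-\omega_k$, the real and imaginary parts of $z_\cc$ lie in $\mathcal E$. The Gram matrix of $(d_l)_{l\in\cc}$ is invertible. It follows that the $m_l$, $l\in\cc$, are constant real multiples of one another, and that $z_\cc$ is a nonzero multiple of the constant vector
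\[
a_\cc=\sum_{l\in\cc}q_ld_l\in\mathcal E\qquad\text{defined by}\qquad d_j\cdot a_\cc=1\quad(j\in\cc).
\]
Note that $\sum q_l=|a_\cc|^2>0$. If $\lambda\in\mathcal E$ is orthogonal to all the $a_\cc$, then $d_k\cdot\lambda=0$ for all active $k$, and so $\lambda=0$. Hence the $a_\cc$ span a dense subspace of $\mathcal E$. By \eqref{star}, the polynomials which vanish on the orbit are stable under differentiation along $a_\cc$. By Taylor's formula, they vanish on all of $\mathcal E$.

Let $j,k$ be in one class. Then $I_{j-1}I_j^2I_{j+1}$ and $I_{k-1}I_k^2I_{k+1}$ are proportional as polynomials on $\mathcal E$. By unique factorization, their factors have the same colours. If $j$ and $k$ had different colours, we would get $\omega_j\equiv aI_k-2I_j$ and $\omega_k\equiv bI_j-2I_k$ with $a,b>0$. Then $(a+2)I_k\equiv(b+2)I_j$, a contradiction. Thus \emph{indices in the same class have the same colour}. In the other direction, \eqref{star} shows that
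\begin{equation}\label{col}
I_k\equiv\theta I_j\quad\Longrightarrow\quad\sum_{l\in\cc}(d_k-\theta d_j)_l\,m_l\equiv0\quad\text{for every class }\cc .
\end{equation}

\noindent$\bullet$ \emph{A repeated colour forces a reflection.} Assume that there is no hole and that some colour is repeated. Choose $j<k$ of the same colour with $D=k-j$ minimal.

If $D\ge3$, apply \eqref{col} to the class of $k-1$. By minimality this class must contain $j-1$. Iterating, it contains $k-1-iD$ for all $i\ge0$, contradicting its finiteness.

If $D=2$, say $I_1\equiv\theta I_{-1}$. Applied to the class of $1$, \eqref{col} shows that it contains $-1$ and that $m_1\equiv\theta m_{-1}$. Taking moduli gives $I_2\equiv I_{-2}$, and then $\omega_1\equiv\omega_{-1}$ gives $\theta=1$.

If $D=1$, note that there is more than one colour, since otherwise the conservation of the norm would make $I$ constant. After a shift and possibly a flip of the indices, $I_1\equiv\theta I_0$ and $2$ has another colour. By \eqref{col}, the class of $2$ contains $-1$. Next, the class of $0$ contains $1$, and $(1+2\theta)m_0\equiv(2+\theta)m_1$. The identity $\omega_0\equiv\omega_1$ reads $3(I_1-I_0)\equiv I_2-I_{-1}$. Its two sides are multiples of $I_0$ and of $I_2$, so both vanish. Hence $\theta=1$ and $m_0\equiv m_1$.

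In the last two cases, the propagation step applies and $u$ is fixed by a reflection.

\noindent$\bullet$ \emph{There are no other coincidences.} Let $u$ be fixed by a reflection of index $\kappa$. Suppose that $\kappa/2\le j<k$ have the same colour. By \eqref{col}, the class of $k+1$ meets $[j-1,k]$. By symmetry it meets $[\kappa/2,k]$. We can repeat the argument with $k+1$ in place of $k$. Then every index above $k$ belongs to the class of an index in $[\kappa/2,k]$, which is impossible because classes are finite. We conclude that the classes are the sets $\{k,\kappa-k\}$ when there is a reflection, and singletons otherwise. This proves (2).

\noindent$\bullet$ \emph{Proof of (1).} Write $\delta$ for the variation in the direction $D\g(u)h\in V(u)$. Composing $\g$ with the flow of $Y^0$, the hypothesis for $P_{-1}$ gives
\[
\sum_k(\delta m_k-\ii t\,m_k\delta\omega_k)\e^{-\ii t\omega_k}=0\qquad(t\in\R),
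\]
with absolute convergence. Fix an active $k$. Near a point where $\omega_k\ne0$, only finitely many $\omega_l$ can equal $\omega_k$. So on a nonempty open set of parameters, $\omega_k$ differs from the frequencies of all the other classes. The terms $k$ and $\kappa-k$ are equal on $V(u)$. Averaging in $t$ and using analyticity, we get $\delta\omega_k\equiv\delta m_k\equiv0$.

The first identity implies $\delta I\equiv0$, so $\delta v_k=\ii\gamma_kv_k$ with $\gamma_k$ real. The second one says that $d_k\cdot\gamma=0$ for active $k$. Without a hole, $\gamma_k=a+bk$. With a hole at $0$, symmetry gives $\gamma_k=a+b|k|$. In that case $\delta P_3$ is a nonzero multiple of $b\,v_1v_{-1}\bar v_2\bar v_{-2}$, so $b=0$. Evaluate at a word $\g$ where $a$ and $b$ are defined, and pull back to $u$. Since $\g$ commutes with phases and translations, this gives (1).
\end{proof}

\section{Entropy analysis: proof of Theorem~\ref{th-main}}\label{sec-ent}

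Suppose that some invariant measure is not concentrated on plane waves. After averaging it over phases and translations, it is invariant for $\Phi$, whatever the value of $\kappa$. A nonzero function is fixed by reflections of at most one index, and this index is preserved by the flow. We may thus restrict the measure to an invariant subset of a ball $\B$, containing no plane wave, on which the index is constant or there is no reflection. Take $\kappa$ equal to this index, or to $0$ if there is none. Then $\Phi_t$ commutes with the symmetries of almost every $u$, so $V(\Phi_tu)=V(u)$.

We pass to an ergodic component $\mu$. The Borel map $u\mapsto V(u)$ is then almost surely equal to a fixed space $V$, and the linearized flow preserves $V$ and $V^\perp$. Let $N(u)$ be the real span of those of the two sequences $(u_k)$ and $(ku_k)$ which belong to $V$. If $p(u)$ is one of them, then $D\Phi_t(u)\,\ii p(u)=\ii p(\Phi_tu)$. By symplecticity,
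\begin{equation}\label{cov}
(p(\Phi_tu),D\Phi_t(u)e)=(p(u),e)\qquad(e\in H).
\end{equation}

\subsection{The entropy is finite}
Let $u$ have law $\mu$ and be independent of $\beta$. The Furstenberg entropy is
\[
\h(T)=\mathsf I(\beta;\Phi_Tu)=\E\,\mathrm{KL}\big((\Phi_T)_*\mu\,\big|\,\mu\big).
\]
For a probability measure $\rho$ on $\B$, put $\mathcal H_\delta(\rho)=\mathsf I(U;U+\delta\xi)$, where $U$ has law $\rho$ and $\xi$ is an independent white noise.

\begin{lemma}\label{lem-fin}
There is $\h\in[0,\infty)$ such that $\h(T)=T\h$, and
\begin{equation}\label{hT}
T\h\le\E\limsup_{\delta\to0}\big[\mathcal H_\delta(\mu)-\mathcal H_\delta((\Psi_T)_*\mu)\big].
\end{equation}
\end{lemma}

\begin{proof}
Fix the path $w$, and let $\Psi$ be the flow of \eqref{young} across a short interval. Let $u$ have an arbitrary law $\rho$ on $\B$, and apply \eqref{immse} to $(u,\Psi u)$. Then $\varphi(0)=\mathcal H_\delta(\rho)$ and $\varphi(1)=\mathcal H_\delta(\Psi_*\rho)$. With $F(u)=(\sqrt{1-\theta}\,u,\sqrt\theta\,\Psi u)$, define $\xi'$ by
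\begin{equation}\label{rep}
y=F(u)+\delta\xi=F(u')+\delta\xi' .
\end{equation}
The pairs $(u,\xi)$ and $(u',\xi')$ have the same law and are conditionally independent given $y$. In particular $\xi$ is independent of $u$, and $\xi'$ is independent of $u'$.

Let $v,v'$ be the solutions starting from $u,u'$. We use the first component of \eqref{rep} if $\theta\le1/2$, and the second one otherwise. Proposition~\ref{prop-ex} gives $\norm{v-v'}_{\X_j}\le C\delta(|\xi|_j+|\xi'|_j)$. By the Cauchy--Schwarz inequality and independence,
\[
\E\big[\norm v_{A,j}\norm{v'}_{A,j}|\xi|_j^2\big]\le\big(\E\norm v_{A,j}^2\,\E|\xi|_j^4\big)^{1/2}\big(\E\norm{v'}_{A,j}^2\big)^{1/2}=C\,\E\norm v_{A,j}^2,
\]
and likewise for $\xi'$. Lemma~\ref{lem-block} now gives
\begin{equation}\label{dom}
\delta^{-2}\,\E|Q_{A,j}|\le C\Xi A^{-0.01}\,\E\norm v_{A,j}^2 .
\end{equation}
The right-hand side is summable, so $|\varphi'|\le C\Xi R^2$. The interval $[0,T]$ is a union of at most $C\Xi^{100}$ short intervals. Therefore the bracket in \eqref{hT} is bounded by $C\Xi^{101}$, uniformly in $\delta$.

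By the chain rule for information, the invariance of $\mu$ and the orthogonality of $S(s)$,
\[
\mathsf I(\beta;\Phi_Tu+\delta\xi)=\mathcal H_\delta(\mu)-\E\,\mathcal H_\delta((\Psi_T)_*\mu).
\]
Lower semicontinuity of the information and Fatou's lemma show that $\h(T)$ is finite and bounded by the right-hand side of \eqref{hT}. Finally, the flow is invertible and $\beta$ has independent increments, so the chain rule gives $\h(T+T')=\h(T)+\h(T')$.
\end{proof}

In particular, $(\Phi_t)_*\mu\ll\mu$ almost surely. We also have, for the total variation norm,
\begin{equation}\label{TV}
\norm{S(s)_*\mu-\mu}_{\mathrm{TV}}\le\sqrt{2\h}\,|s| .
\end{equation}
Indeed, let $f$ be a smooth function of finitely many modes with $|f|\le1$. By the inequalities of Pinsker and Cauchy--Schwarz, $|\E[\beta(\tau)f(\Phi_\tau u)]|\le\tau\sqrt{2\h}$. Since $\Psi_\tau u-u=O(\tau^{0.6})$ in $L^2(\Omega)$, this expectation equals $\tau\int\partial_sf(S(s)u)|_{s=0}\,\dd\mu+o(\tau)$. Let $\tau\to0$, apply the result to $f\circ S(s)$, and integrate in $s$.

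\subsection{Tangent directions}
The next result says that all the directions of $V$ orthogonal to $N(u)$ are tangent to $\mu$.

\begin{proposition}\label{prop-tan}
Let $f_j$ be $C^1$ functions on $H$ which tend to zero uniformly on $\B$, with gradients uniformly bounded on $\B$. Let $Z$ be bounded and measurable, with $Z(u)\in V$ and $Z(u)\perp N(u)$. Then $\int(\nabla f_j,Z)\,\dd\mu\to0$.
\end{proposition}

\begin{proof}
Composing $f_j$ with the projection on $V$ and taking a subsequence, we may assume that $\nabla f_j$ converges weakly in $L^2(\mu;V)$ to some $g$. We must show that $g(u)\in N(u)$.

\noindent$\bullet$ Let $\bar\mu$ be the average of $S(s)_*\mu$ over a period. By \eqref{TV}, $\mu=p\,\bar\mu$ for some density $p$. Moreover $s\mapsto p(S(s)v)$ has bounded variation, with a $\bar\mu$-integrable total variation, so its essential supremum is $\bar\mu$-integrable.

Let $s_0$ be uniform on $\T$ and independent of $(u,\beta)$, and put $s_t=s_0+w(t)$. The process $(S(-s_t)\Phi_tu,s_t)$ is stationary, with law $p(S(s)v)\,\bar\mu(\dd v)\,\dd s/2\pi$. Its first component solves $\dot v=\N_{s_t}(v)$ mode by mode. Let $\psi$ be a trigonometric polynomial and $f$ a $C^1$ function of finitely many modes. It\^o's formula for $\psi(s_t)f(v(t))$ gives
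\begin{equation}\label{stat}
\Big|\int(\nabla f,Z_\psi)\,\dd\bar\mu\Big|\le C_\psi\sup_\B|f|,\qquad Z_\psi(v)=\int_\T\psi(s)\,p(S(s)v)\,\N_s(v)\,\dd s .
\end{equation}
By Zygmund's inequality $\int_\T\norm{S(s)v}_{L^4}^4\dd s\le C\norm v^4$, the field $Z_\psi$ is in $L^1(\bar\mu;H)$. Using $f\circ\Pi_N$, we extend \eqref{stat} to all $C^1$ functions with bounded gradient on $\B$.

\noindent$\bullet$ Fix $t$ and $w$ such that $(\Phi_t)_*\mu\ll\mu$. Along a subsequence, the gradients of $f_j\circ\Phi_t^{-1}$ converge weakly in $L^2(\bar\mu;H)$ to some $\tilde g$. Apply \eqref{stat} to the products of these functions with an arbitrary smooth function of finitely many modes. We obtain $(\tilde g,Z_\psi)=0$ almost everywhere, for all $\psi$. Hence $(\tilde g(v),\N_s(v))=0$ for almost all $(v,s)$ such that $p(S(s)v)>0$. Since $(\Phi_t)_*\mu\ll\bar\mu$, we also have $\tilde g(\Phi_tu)=D\Phi_t(u)^{-T}g(u)$ for $\mu$-almost every $u$.

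Put $v(t)=\Psi_tu$ and $g(t)=D\Psi_t(u)^{-T}g(u)=\ii D\Psi_t(u)(-\ii g(u))$. We have shown that
\[
\Gamma_s(u,w,t)=\big(g(t),\N_{w(t)+s}(v(t))\big)
\]
vanishes almost everywhere on the set where $p(S(s)\Phi_tu)>0$. By \eqref{TV}, the complement of this set has probability $O(|s|)$. By Proposition~\ref{prop-ex}(4), $\Gamma_s\to\Gamma_0$ in $L^1(\dd t)$ as $s\to0$. Therefore $\Gamma_0=0$ almost everywhere.

\noindent$\bullet$ Thus, for $\mu$-almost every $u$ and almost every $w$,
\[
\sum_n\int_0^t\big(g(r),Y^n(v(r))\,\dd\ell_n(r)\big)=0\qquad\text{for all }t .
\]
This is a closed condition on the control. By Lemma~\ref{lem-supp}, $(D\g(u)^{-T}g(u),Y_c(\g u))=0$ whenever $c$ is admissible and the letters of $\g$ are positive multiples of admissible sequences. By linearity and analyticity, the same holds for all $c$ and all $\g\in\mathcal G$. This is the hypothesis of Proposition~\ref{prop-orb}(1) for $h=-\ii g(u)$. Hence $g(u)\in N(u)$.
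\end{proof}

\subsection{The entropy vanishes}

\begin{proposition}\label{prop-zero}
One has $\h=0$.
\end{proposition}

\begin{proof}
Fix $T$, the path $w$ and $\theta\in(0,1)$. We use the interpolation \eqref{rep}, now with $\Psi=\Psi_T$ and $\rho=\mu$. Put
\[
J=D\Psi_T(u),\qquad G=J^TJ,\qquad G_\theta=1-\theta+\theta G,\qquad\Lambda_\theta=(G-1)G_\theta^{-1}.
\]
Summing over short intervals, the bounds of Lemma~\ref{lem-block} and \eqref{dom} remain true, with constants depending on $w$ and $T$.

\noindent$\bullet$ \emph{The limit $\delta\to0$.} One has $\E\norm{u-u'}^2\to0$, as is seen by estimating $u$ from finitely many modes of $y$. So any sequence $\delta\to0$ has a subsequence along which $(u,u',\xi,\xi')$ converges in law to some $(u,u,\xi,\xi')$, with the noises in $W\times W$. In the limit, each of $\xi$ and $\xi'$ is white and independent of $u$.

Let $z=(\xi'^0-\xi^0)/\sqrt{1-\theta}$. Before the limit, $z=(u-u')/\delta$. By Proposition~\ref{prop-ex}(2), in the limit
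\begin{equation}\label{z}
\sqrt{1-\theta}\,z=\xi'^0-\xi^0,\qquad\sqrt\theta\,Jz=\xi'^1-\xi^1 .
\end{equation}
Each $Q_{A,j}/\delta^2$ is a continuous function of $(u,u',z)$ and is bounded in $L^2(\Omega)$. By \eqref{dom}, we may pass to the limit term by term in \eqref{immse}. In the limit, $\E[|z|_j^2\,|\,u]\le C$ uniformly in $j$, and $|z-\Pi_Nz|_j\to0$. Lemma~\ref{lem-block} and dominated convergence then give
\begin{equation}\label{lim}
\varphi'(\theta)\longrightarrow\frac14\lim_{N\to\infty}\E\,(\Pi_Nz,(G-1)\Pi_Nz)=\frac12\,\E\tr\big((G-1)\mathsf C\big).
\end{equation}
Here $\mathsf C(u)\geq0$ is the bounded operator defined by $\E[(z,e)^2\,|\,u]=2(e,\mathsf Ce)$. Since $z$ is fixed by the symmetries defining $V$, the operator $\mathsf C$ vanishes on $V^\perp$. From now on, all operators are restricted to $V$.

\noindent$\bullet$ \emph{The covariance.} By \eqref{z}, $(z,G_\theta e)=(\xi'-\xi,DF(u)e)$. Hence $G_\theta\mathsf CG_\theta=G_\theta-\Sigma$, where the symmetric operator $\Sigma(u)$ is given by
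\[
(e,\Sigma e)=\E\big[(\xi,DF(u)e)(\xi',DF(u)e)\,\big|\,u\big].
\]
Let $Z$ be a bounded measurable field. Approximate $DF\,Z$ in $L^2(\mu)$ by continuous fields with finitely many modes. The conditional independence in \eqref{rep} gives
\begin{equation}\label{Sig}
\E\,(Z,\Sigma Z)=\lim_{\delta\to0}\E\Big[\E\big[(\xi,DF(u)Z(u))\,\big|\,y\big]^2\Big].
\end{equation}
Thus $0\le\Sigma\le G_\theta$.

Suppose now that $Z\perp N$. Let $\chi_\delta(y)$ be the sign of the conditional expectation in \eqref{Sig}, and set $f_\delta(u)=\delta\,\E\chi_\delta(F(u)+\delta\xi)$, with $u$ fixed. Then $|f_\delta|\le\delta$. By the Cameron--Martin formula, $f_\delta$ is $C^1$, its gradient is uniformly bounded on $\B$, and the $L^1$-norm of the conditional expectation equals $\int(\nabla f_\delta,Z)\dd\mu$. This tends to zero by Proposition~\ref{prop-tan}. The conditional expectation is bounded in $L^4$, so \eqref{Sig} vanishes. Therefore the range of $\Sigma(u)$ is contained in $N(u)$.

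\noindent$\bullet$ \emph{Integration in $\theta$.} Let $\tilde\Sigma=G_\theta^{-1/2}\Sigma G_\theta^{-1/2}$, so that $\tr((G-1)\mathsf C)=\tr\Lambda_\theta-\tr(\Lambda_\theta\tilde\Sigma)$. We have $0\le\tilde\Sigma\le\pi_\theta$, where $\pi_\theta$ is the orthogonal projection on $G_\theta^{-1/2}N(u)$ and has rank at most two. Let $(p_i)$ be an orthonormal basis of $N(u)$, and let $B_\theta$ be the matrix $((p_i,G_\theta^{-1}p_j))$. Then
\[
\tr(\Lambda_\theta\pi_\theta)=-\partial_\theta\log\det B_\theta,\qquad-\frac1{1-\theta}\le\Lambda_\theta\le\frac1\theta .
\]
Consequently,
\[
\tr(\Lambda_\theta\tilde\Sigma)\le4-\mathbf 1_{\theta\le1/2}\,\partial_\theta\log\det B_\theta ,
\]
and this bound does not depend on the subsequence. On the other hand, $G$ is positive and symplectic, so it is conjugate to $G^{-1}$. Therefore
\[
\int_0^1\tr\Lambda_\theta\,\dd\theta=\log\det G=0 .
\]
Since $\varphi'$ is bounded, \eqref{lim}, Fatou's lemma and \eqref{hT} give
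\begin{equation}\label{last}
T\h\le2+\tfrac12\,\E\log(1/\det B_{1/2}),
\end{equation}
where the expectation is now over $u$ and $w$.

\noindent$\bullet$ \emph{The limit $T\to\infty$.} Apply the multiplicative ergodic theorem to $J_T=D\Phi_T(u)|_V$, over the two-sided stationary solution. Its hypotheses follow from Lemmas~\ref{lem-bm} and~\ref{lem-block} and Proposition~\ref{prop-ex}. Note that $J_T^TJ_T=G$. Let $e\in E^+$. By \eqref{cov}, $(p(u),e)=(p(\Phi_{-T}u),J_{-T}e)$. The right-hand side tends to zero along recurrence times, so $N(u)\perp E^+$.

Hence there are $b_i\in E^0$ with $(p_i,b_j)=\delta_{ij}$. For a unit vector $p=\sum c_ip_i$ and $b=\sum c_ib_i$, we have $1=(p,b)^2\le(p,G_{1/2}^{-1}p)(b,G_{1/2}b)$. It follows that, almost surely,
\[
\limsup_{T\to\infty}\frac1T\log(1/\det B_{1/2})\le4\eta .
\]
This quantity is at most $4T^{-1}\log\norm{J_T}$, which is bounded by a Birkhoff average of an integrable function. Its positive part is thus uniformly integrable. Dividing \eqref{last} by $T$ gives $\h\le2\eta$, and $\eta>0$ is arbitrary.
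\end{proof}

\subsection{Conclusion}
Since $\h=0$, almost every $\Phi_t$ preserves $\mu$. By \eqref{TV}, so does $S(s)$, and hence so does almost every $\Psi_t$. By Lemma~\ref{lem-supp}, $\mu$ is invariant under the flow of $Y_c$ for admissible $c$. Thus $\int(\nabla f,Y_c)\dd\mu=0$ for all $C^1$ functions $f$ with bounded gradient on $\B$. By linearity this holds for all $c$, so $\mu$ is invariant under $\mathcal G$.

Restrict $\mu$ to a $\mathcal G$-invariant set of positive measure on which Proposition~\ref{prop-orb}(2) holds with the same $(k_0,r)$, normalize it, and relabel the modes. A nonzero analytic function of the parameters of a word vanishes on a null set. By invariance and Fubini's theorem, we therefore have, $\mu$-almost surely, $I_k>0$ and $\omega_k\ne\omega_l$ for distinct $k,l\ge0$.

Invariance under the flows of $cY^{-1}+\bar cY^1$ means that $\sum_j\int\mathcal D_jf\,\dd\mu=0$, where
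\[
\mathcal D_j=\sum_i\big(\partial_{\bar v_i}m_j\,\partial_{v_i}-\partial_{v_i}m_j\,\partial_{\bar v_i}\big).
\]
Take $f=\chi(I_1,\dots,I_l)/m_k$, with $1<k<l$ and $\chi$ smooth and compactly supported in the open positive orthant. Only the indices $0\le j\le l+1$ contribute. The flow of $Y^0$ multiplies $\mathcal D_jf$ by $\e^{-\ii t(\omega_j-\omega_k)}$, so its integral vanishes for $j\ne k$. As $\mathcal D_kf=-d_k\cdot\nabla\chi$, we obtain $\int d_k\cdot\nabla\chi\,\dd\mu=0$.

The vector $\lambda=(l-2)e_1-(l-1)e_2+e_l$ is a linear combination of the $d_k$ with $1<k<l$. So the law of $(I_1,\dots,I_l)$ is conditionally uniform on the segments of the orthant parallel to $\lambda$. On such a segment, in units of $\lambda$, the distance to one end is $I_2/(l-1)$ and the distance to the other end is at most $I_l$. Hence
\[
\mu\big((l-1)I_l\ge I_2\big)\ge\tfrac12\qquad\text{for every }l\ge3 .
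\]
But $I_2>0$ almost surely, and $\liminf_{l\to\infty}l\int I_l\,\dd\mu=0$ because $\sum_lI_l\le R^2$. This contradiction proves Theorem~\ref{th-main}.\qed

\end{document}
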